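\documentclass{amsproc}
\usepackage{amssymb,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\sD}{\mathscr D}
\newcommand{\sM}{\mathscr M}
\newcommand{\nchi}{\mathfrak n_\chi}
\newcommand{\fZ}{\mathfrak Z}
\newcommand{\fG}{\mathfrak G}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\hgt}{\operatorname{ht}}

\begin{document}

\title[Archimedean transfer of Kloosterman integrals]{Kloosterman integrals, the duality involution and archimedean smooth transfer for Galois symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
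Let $G$ be a quasi-split reductive group over $\R$. Twisting complex conjugation by the duality anti-involution gives a second real form $X$ of the variety $G$, which is a union of Galois symmetric spaces. We prove that Schwartz functions on $G(\R)$ and on $X$ have the same regular Kloosterman integrals, up to an explicit transfer factor. A line bundle on $X$ is needed when the derived group is not simply connected.

This is the archimedean smooth transfer in the Jacquet--Ye comparison for an arbitrary quasi-split group. For $\GL_n$ it is a theorem of Aizenbud and Gourevitch. The Fourier transform on matrices, on which their proof depends, is replaced by the resolvent of the Casimir operator.
\end{abstract}

\maketitle

\section{Introduction}

Let $E/F$ be a quadratic extension of local fields and $H$ a reductive group over $F$. A representation of $H(E)$ is called distinguished if it carries a nonzero $H(F)$-invariant linear form. Prasad \cite{Pr} conjectures that such representations are governed by base change from the opposition group $H^{op}$, the quasi-split twist of $H$ by the duality involution.

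When $H$ is a unitary group, $H^{op}=\GL_n$, and the main tool is the relative trace formula of Jacquet and Ye \cite{JY}; see \cite{FLO} for its consequences. It compares Kloosterman integrals on $\GL_n(F)$ with Kloosterman integrals on Hermitian matrices. Its fundamental lemma is due to Ng\^o \cite{Ng} and Jacquet \cite{J2}. Smooth transfer was proved by Jacquet \cite{J1} over $p$-adic fields, and by Aizenbud and Gourevitch \cite{AG2} for $\C/\R$.

Both proofs of transfer use the Fourier transform on $n\times n$ matrices. Mao and Wan \cite{MW} have recently used Fourier transforms to prove fundamental lemmas in other comparisons, and germ expansions for split $p$-adic groups are studied in \cite{CCL}. A general reductive group, however, is not open in a vector space. As far as we know, archimedean transfer has been available only for $\GL_n$ and for the cases that reduce to it. The purpose of this paper is to prove it for every quasi-split real group.

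We start from the work of Yang \cite{Y} over finite fields, which extends \cite{AM}. Yang shows that the duality anti-involution fixes the double cosets that can support a Bessel function. Thus $G(F)$ and its twisted form have the same relevant orbits, and Bessel functions can be summed over the two sets orbit by orbit. Over $\R$ we likewise treat the two spaces as real forms of one complex variety with one set of relevant orbits. The new difficulty is that these orbits are glued together, and the two gluings have to be compared.

To state the result, let $G$ be a connected quasi-split reductive group over $\R$, with a Borel subgroup $TU$ defined over $\R$. We identify varieties with their complex points. Fix the following data, both defined over $\R$:
\begin{itemize}
\item an involutive anti-automorphism $\tau$ of $G$ which fixes $T$ pointwise;
\item a homomorphism $\chi\colon U\to\mathbb G_a$ which is nontrivial on every simple root subgroup.
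\end{itemize}
The automorphism $g\mapsto\tau(g)^{-1}$ is the duality involution, up to conjugation by an element of the adjoint group. Put
\[
X=\{x\in G\mid \tau(\bar x)=x\}.
\]
The group $G(\C)$ acts on $X$ by $x\mapsto\tau(\bar g)xg$. There are finitely many orbits, and the stabilizers are inner forms of $G^{op}$. For $a\in T(\R)$ and Schwartz functions $f\in\cS(G(\R))$, $\Phi\in\cS(X)$, set
\begin{align*}
I(a,f)&=\int_{U(\R)^2}f(\tau(u_1)au_2)\,e^{i(\chi(u_1)+\chi(u_2))}\,du_1\,du_2,\\
J(a,\Phi)&=\int_{U(\C)}\Phi(\tau(\bar u)au)\,e^{i(\chi(\bar u)+\chi(u))}\,du .
\end{align*}
If the derived group $G_\der$ is simply connected, choose a character $\varrho$ of the complex torus $T$ with $\langle\varrho,\alpha^\vee\rangle=1$ for all simple roots $\alpha$. The transfer factor is $\gamma(a)=\varrho(a)/|\varrho(a)|$. We say that $f$ and $\Phi$ are \emph{transfers} of each other if
\[
I(a,f)=\gamma(a)J(a,\Phi)\qquad\text{for all }a\in T(\R).
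\]

\begin{thm}\label{main}
Assume that $G_\der$ is simply connected. Every $f\in\cS(G(\R))$ has a transfer in $\cS(X)$, and every $\Phi\in\cS(X)$ has a transfer in $\cS(G(\R))$.
\end{thm}

\begin{cor}\label{cor}
If $G$ is semisimple and simply connected, transfer induces an isomorphism of Fr\'echet spaces $\cS(G(\R))/\ker I\cong\cS(X)/\ker J$ which commutes with the center of $U(\mathfrak g)$.
\end{cor}

The hypothesis on $G_\der$ is removed in Theorem \ref{general}. For $G=\GL_n$ we recover the transfer theorem of \cite{AG2} for the group. Only the regular orbits are compared here, and we make no claim about transfer within compactly supported functions.

Let us describe the proof. Let $\Delta=(\Delta_1,\dots,\Delta_r)$ be the generalized principal minors. Away from $\Delta=0$, transfer follows by induction from Levi subgroups, as in \cite{J1,AG2}. The equivariant distributions supported on $\Delta=0$ form a free module over the center of $U(\mathfrak g)$, and it is enough to find matching functions which detect them. We produce such functions by applying the resolvent of the Casimir operator to matching functions supported away from $\Delta=0$.

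The essential point is that the two resolvents agree on Kloosterman integrals. This is a statement of Hartogs type. It holds for $r\ge2$ because a free module over a polynomial ring in $r$ variables has depth $r$. Only $\mathrm{SL}_2$ requires a computation. Finally, the resolvent does not preserve Schwartz functions, and we correct this by an algebraic finiteness theorem.

Section \ref{prelim} sets up the notation. Section \ref{closed} treats distributions supported on $\Delta=0$, and Section \ref{finite} proves the finiteness theorem. The resolvents are compared in Section \ref{L2}. Theorem \ref{main} is proved in Section \ref{proof} and extended to all $G$ in Section \ref{last}.

\section{General notations and preliminaries}\label{prelim}

\subsection{The two real forms}
Let $\mathbf G=G\times G$ act on $G$ on the right by $y\cdot(g_1,g_2)=\tau(g_1)yg_2$. Let $\mathbf N=U\times U$, and write $\fG$, $\mathfrak n$ for the Lie algebras. We use the letter $\chi$ also for the homomorphism $\chi(u_1)+\chi(u_2)$ on $\mathbf N$ and for its differential.

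The map $\tau$ intertwines the action with the exchange of the two factors, and this exchange preserves $\chi$. So $(G,\mathbf G,\mathbf N,\chi)$ has two real forms. We let $(Y,\mathcal G,N)$ stand for either of
\[
\bigl(G(\R),\,G(\R)^2,\,U(\R)^2\bigr),\qquad \bigl(X,\,\{(\bar g,g)\mid g\in G\},\,\{(\bar u,u)\mid u\in U\}\bigr).
\]
In both cases $Y\cap T=T(\R)$. The integrals $I$ and $J$ are the two instances of
\[
I_Y(a,f)=\int_Nf(a\cdot n)\,e^{i\chi(n)}\,dn .
\]
The orbit $a\cdot N$ is closed and free, so this is a continuous linear form on $\cS(Y)$.

Theorem \ref{main} does not depend on the Haar measures. Nor does it depend on $\varrho$: two choices differ by a character $\nu$ of $G$, and $\nu/|\nu|$ is an $N$-invariant multiplier of $\cS(Y)$.

\subsection{Functions and differential operators}
We use Schwartz functions on Nash manifolds as in \cite{AG1}. If $V\subset Y$ is open and semialgebraic, $\cS(V)$ consists of the elements of $\cS(Y)$ that vanish to infinite order outside $V$. Moreover $\cS(V_1\cup V_2)=\cS(V_1)+\cS(V_2)$.

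The ring $\sD=\C[G]\,U(\fG)$ of algebraic differential operators on $G$ acts on $C^\infty(Y)$ for both real forms. It acts on distributions on the right, by $(\xi D)(f)=\xi(Df)$. Put
\[
\nchi=\{Z+i\chi(Z)\mid Z\in\mathfrak n\}\subset\sD .
\]
A \emph{Bessel distribution} is a tempered distribution $\xi$ on $Y$ with $\xi\,\nchi=0$. Each $I_Y(a,\cdot)$ is one.

\subsection{The semisimple case}\label{ss}
From here to the end of Section \ref{L2}, $G$ is semisimple and simply connected, of absolute rank $r\ge1$.

The irreducible representation $V_\lambda$ of highest weight $\lambda$ has a nondegenerate symmetric form with $(gv,w)=(v,\tau(g)w)$. Write $c_{v,w}(y)=(v,yw)$. Let $V_j$ be the representation with fundamental highest weight $\omega_j$, and $v_j$ a highest weight vector with $(v_j,v_j)=1$. The functions $\Delta_j=c_{v_j,v_j}$ are invariant under $\mathbf N$ and $\tau$, and restrict to $\omega_j$ on $T$.

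On either real form, $\Delta=(\Delta_j)$ takes values in the real vector space
\[
\mathfrak B=\{(\delta_j)\in\C^r\mid \delta_{\bar\jmath}=\bar\delta_j\},
\]
where $j\mapsto\bar\jmath$ is the Galois action on the simple roots. Put $Y'=Y\smallsetminus\Delta^{-1}(0)$. Let $\cB_0(Y)$ be the space of Bessel distributions supported on $\Delta^{-1}(0)$. The factor $\gamma=\sgn\prod_j\Delta_j$ is locally constant on $T(\R)$.

Let $\fZ\subset\sD$ be the algebra of bi-invariant operators, that is, the center of $U(\mathfrak g)$. It is a polynomial ring in $r$ generators, one of which can be taken to be the Casimir operator $C$. On the big cell $T\times\mathbf N$, an element $z\in\fZ$ is congruent modulo the right ideal generated by $\nchi$ to an algebraic differential operator $z_T$ on $T$. Hence
\begin{equation}\label{radial}
I_Y(zf)=z_T\,I_Y(f),
\end{equation}
with the same $z_T$ for both real forms. Here $I_Y(f)$ denotes the function $a\mapsto I_Y(a,f)$.

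\section{Bessel distributions supported on $\Delta=0$}\label{closed}

An $\mathbf N$-orbit in $G$ is \emph{relevant} if $\chi$ vanishes on the stabilizers of its points. The next lemma is the part of the classification in \cite[\S4]{Y} that we need.

\begin{lem}\label{relevant}
There are finitely many relevant orbits in $\Delta^{-1}(0)\subset G$. Each is closed and of the form $O=y_0U=\tau(U)y_0$, where $y_0$ represents the longest Weyl element $w_0$.
\end{lem}

\begin{proof}
Every orbit contains a point $y=\dot wt$ with $t\in T$ and $\dot w$ a fixed representative of a Weyl element $w$. Suppose that $\alpha$ is simple and $w\alpha<0$. Then $(\tau(yu^{-1}y^{-1}),u)$ stabilizes $y$ for $u\in U_\alpha$. If the orbit is relevant, this forces $-w\alpha$ to be simple, and it determines $\alpha(t)$.

By \cite[Lemma 89]{St}, applied to $w_0w$, the element $w$ is then the longest element of a standard Levi subgroup. If that subgroup omits the $j$-th simple root, then $\Delta_j(y)\ne0$. So $w=w_0$, and $t$ is determined up to the finite center.
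\end{proof}

Let $\mathfrak m\subset\C[\Delta]$ be the ideal generated by the $\Delta_j$. A distribution of order at most $k$ supported on $\Delta^{-1}(0)$ is killed by $\mathfrak m^{k+1}$.

\begin{prop}\label{structure}
\textup{(1)} The space $\cS(Y)/(\mathfrak m^k\cS(Y)+\nchi\cS(Y))$ has finite dimension. Its dual is the subspace of $\cB_0(Y)$ killed by $\mathfrak m^k$.

\textup{(2)} The support of an element of $\cB_0(Y)$ is a union of sets $O\cap Y$, with $O$ as in Lemma \ref{relevant}.

\textup{(3)} The $\fZ$-module $\cB_0(Y)$ is free.
\end{prop}

\begin{proof}
Consider the coherent right $\sD$-module $\sM_k=\sD/(\nchi\sD+\mathfrak m^k\sD)$, which is supported on $\Delta^{-1}(0)$. Since $\operatorname{ad}\mathfrak n$ is locally nilpotent on $\sD$, the action of $\nchi$ on $\sM_k$ is locally nilpotent. In other words, $\sM_k$ is $(\mathbf N,\chi)$-equivariant.

Let $S$ be an irreducible component of its support. By Kashiwara's lemma and generic freeness, over a dense open subset of $S$ the module comes from a $D$-module on $S$ with nonzero fibres. If $Z\in\mathfrak n$ vanishes at a point $y$ of this subset, it acts on the fibre at $y$ by its trace on $T_yS$, up to sign. This trace is zero. As $Z+i\chi(Z)$ acts locally nilpotently, $\chi(Z)=0$. So a general point of $S$ is relevant, and $S$ is one of the orbits $O$.

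These orbits are closed and disjoint, and their stabilizers are connected. By Kashiwara's lemma again, $\sM_k$ is a finite direct sum of the simple modules
\[
\delta_O=\sD/(\mathscr I_O\sD+\nchi\sD),
\]
where $\mathscr I_O$ is the ideal of $O$.

The space in (1) is $\sM_k\otimes_\sD\cS(Y)$, so we must bound the dimension of $\cS(Y)/(\mathscr I_O\cS(Y)+\nchi\cS(Y))$. If $O\cap Y$ is empty, then $\mathscr I_O\cS(Y)=\cS(Y)$. Otherwise $O$ is defined over $\R$ for the real structure of $Y$, and $O\cap Y$ is a single $N$-orbit, isomorphic to a real affine space. Restriction identifies $\cS(Y)/\mathscr I_O\cS(Y)$ with $\cS(O\cap Y)$. After multiplication by $e^{i\chi}$, the quotient by $\nchi$ is the top de Rham cohomology of this affine space with Schwartz coefficients, which has dimension one.

This proves the finiteness in (1). A continuous linear map of Fr\'echet spaces with finite-dimensional cokernel has closed image, which gives the description of the dual.

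A tempered distribution has finite order. So each element of $\cB_0(Y)$ generates a quotient of some $\sM_k$, and (2) follows. It also follows that the $\sD$-module generated by $\cB_0(Y)$ is a direct sum of modules $\delta_O$, and $\cB_0(Y)$ is the subspace killed by $\nchi$.

Let $\delta$ be the generator of $\delta_O$. The second factor $U$ of $\mathbf N$ acts simply transitively on $O$. It commutes with the first copy of $\mathfrak g$, in which the opposite Borel subalgebra gives a frame of the normal bundle. Hence the vectors of $\delta_O$ which are equivariant for the second factor form the module $\delta\,U(\mathfrak g)$. This is the $\mathfrak g$-module induced from a nondegenerate character of $\operatorname{Lie}U$. By Kostant's theorem \cite{Ko}, its Whittaker vectors form a free $\fZ$-module of rank one. This proves (3).
\end{proof}

\begin{prop}\label{borel}
Let $\mathcal T\subset\cS(Y)$ be a subspace which contains $\cS(Y')$ and $\nchi\cS(Y)$, and is stable under multiplication by $\beta(\Delta)$ for all $\beta\in C_c^\infty(\mathfrak B)$. If no nonzero element of $\cB_0(Y)$ vanishes on $\mathcal T$, then $\mathcal T=\cS(Y)$.
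\end{prop}

\begin{proof}
By Proposition \ref{structure}(1), there are $f_1,\dots,f_m\in\mathcal T$ which span $\cS(Y)$ modulo $\mathfrak m\cS(Y)+\nchi\cS(Y)$. Let $(Z_b)$ be a basis of $\nchi$. The $Z_b$ commute with all functions of $\Delta$. Given $f\in\cS(Y)$, repeated use of the spanning property gives $c_{j\kappa}\in\C$ and $g_{b\kappa}\in\cS(Y)$, indexed by multi-indices $\kappa$, such that for every $k$
\[
f-\sum_{|\kappa|<k}\Delta^\kappa\Bigl(\sum_jc_{j\kappa}f_j+\sum_bZ_bg_{b\kappa}\Bigr)\in\mathfrak m^k\cS(Y).
\]
By Borel's lemma choose $\beta_j\in C_c^\infty(\mathfrak B)$ with Taylor series $\sum_\kappa c_{j\kappa}\delta^\kappa$ at $0$.

Fix $\beta\in C_c^\infty(\mathfrak B)$ equal to $1$ near $0$. Every Schwartz seminorm of $\Delta^\kappa\beta(\Delta/\varepsilon)g_{b\kappa}$ which involves fewer than $|\kappa|$ derivatives tends to $0$ with $\varepsilon$. So, if the $\varepsilon_\kappa$ decrease fast enough, the series
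\[
g_b=\sum_\kappa\Delta^\kappa\beta(\Delta/\varepsilon_\kappa)g_{b\kappa}
\]
converges in $\cS(Y)$. The function $f-\sum\beta_j(\Delta)f_j-\sum Z_bg_b$ vanishes to infinite order on $\Delta^{-1}(0)$. It therefore lies in $\cS(Y')$, and $f\in\mathcal T$.
\end{proof}

\section{A finiteness theorem}\label{finite}

The following result is a noncommutative form of the finiteness of $\Delta$ on regular centralizers. It is close to the description of the quantum Toda lattice in \cite{BF}. We give a direct proof, by a variant of the Kazhdan filtration used in \cite{Ko,GG}.

\begin{thm}\label{fin}
There is a finite set $\mathcal F\subset\C[G]$ such that
\[
\sD=\nchi\sD+\sum_{b\in\mathcal F}\C[\Delta]\,b\,U(\fG).
\]
\end{thm}

\begin{proof}
Put $\hgt\mu=\langle\mu,\rho^\vee\rangle$. Give an element of weight $\mu$ in either copy of $\mathfrak g$ the degree $1-\hgt\mu$. For $v,w\in V_\lambda$ of weights $\mu,\mu'$, give $c_{v,w}$ the degree $3\hgt\lambda-\hgt\mu-\hgt\mu'$. This is positive if $\lambda\ne0$. Filter $\sD$ by the total degree of products of these elements. Commutators lower the degree, so $\operatorname{gr}\sD$ is commutative.

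Give $\sM=\sD/\nchi\sD$ the quotient filtration. In any product we can move the elements of $\mathfrak n$ to the left without raising the degree. Modulo $\nchi\sD$, the simple root vectors, which have degree $0$, then become scalars, and the other root vectors in $\mathfrak n$ become zero. All remaining factors have nonnegative degree.

Hence the filtration of $\sM$ vanishes in negative degrees, and $A=\operatorname{gr}\sM$ is a nonnegatively graded commutative algebra. The symbol of $c_{v,w}c_{v',w'}$ depends only on the projections of $v\otimes v'$ and $w\otimes w'$ to the Cartan component. It follows that $A$ is generated by the symbols of $\fG$ and of the matrix coefficients of $V_1,\dots,V_r$.

Consider a complex point of $\operatorname{Spec}A$. It assigns values to these symbols, so it gives bilinear forms $b_j$ on $V_j$ and, through the Killing form, two elements $x_1,x_2\in\mathfrak g$. Because $\nchi$ maps to zero, each $x_k$ lies in $e^-+\operatorname{Lie}(TU)$. Here $e^-$ is a sum of nonzero vectors of all the negative simple roots.

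Let $(X_a)$, $(X^a)$ be dual weight bases of $\mathfrak g$, and let superscripts $(1)$, $(2)$ indicate the two copies of $\mathfrak g$. The invariance of $\sum X^a\otimes X_a$ gives the identity of vector fields
\[
\sum_ac_{X^av,w}\,X_a^{(1)}=\sum_ac_{v,X^aw}\,X_a^{(2)} .
\]
For weight vectors $v,w$ all its terms have the same degree. Therefore
\begin{equation}\label{intertwine}
b_j(x_1v,w)=b_j(v,x_2w).
\end{equation}

We claim that $b_j\ne0$ implies $b_j(v_j,v_j)\ne0$. The form $b_j\otimes b_j$ factors through the Cartan component of $V_j\otimes V_j$ in each variable. So $b_j=\xi_1\otimes\xi_2$ has rank one, and $\xi_k\otimes\xi_k$ lies in the Cartan component of $V_j^*\otimes V_j^*$. By the theorem of Kostant and Lichtenstein \cite{Li}, $\xi_k$ is in the orbit of an extremal weight vector. By \eqref{intertwine}, it is an eigenvector of $x_k$.

The action of $U$ preserves both $e^-+\operatorname{Lie}(TU)$ and the number $\xi_k(v_j)$. By the Bruhat decomposition we may thus assume that $\xi_k$ is itself an extremal weight vector. Comparing weights in the eigenvector equation shows that it is killed by all negative simple root vectors. So it has lowest weight, and $\xi_k(v_j)\ne0$. The claim follows.

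By the Nullstellensatz, the symbols of the matrix coefficients of the $V_j$ are nilpotent in $A/(\Delta_1,\dots,\Delta_r)$. This quotient is therefore generated over $S(\fG)$ by the symbols of finitely many functions. Since the $\Delta_j$ have positive degree, the same symbols generate $A$ over $\C[\Delta]\otimes S(\fG)$. Induction on the degree lifts this to $\sM$.
\end{proof}

Give $Y$ the measure defined by an invariant algebraic volume form on $G$. Let $\cH(Y)$ be the Fr\'echet space of smooth vectors in the representation $L^2(Y)$ of $\mathcal G$. It consists of the smooth $v$ with $Dv\in L^2(Y)$ for all $D\in U(\fG)$, and it contains $\cS(Y)$ continuously.

Let $p_1=1,p_2,\dots$ be a basis of a finite-dimensional $\mathbf G$-stable subspace which generates $\C[G]$, and put $P=\sum|p_j|^2$ on $Y$. Then $P$ is proper, it is the restriction of an element of $\C[G]$, and $|DP|\le C_DP$ for $D\in U(\fG)$. Take a smooth partition of unity $1=\sum_{k\ge0}\phi_k$, with $\phi_k=\phi(P/2^k)$ supported where $2^{k-1}\le P\le2^{k+1}$.

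The $U(\fG)$-derivatives of the $\phi_k$ are bounded uniformly in $k$. So $\sum\phi_kv$ converges to $v$ in $\cH(Y)$, and $C_c^\infty(Y)$ is dense in $\cH(Y)$. By Sobolev's inequality on homogeneous spaces (see \cite{Be}), there is a constant $A_0$ such that
\begin{equation}\label{growth}
|Dv|\le C_{D,v}P^{A_0}\qquad(v\in\cH(Y),\ D\in U(\fG)).
\end{equation}

\begin{prop}\label{trunc}
Fix $\beta\in C_c^\infty(\mathfrak B)$ equal to $1$ near $0$. For each $v\in\cH(Y)$ there is $v^\sharp\in\cS(Y)$ such that, for every Bessel distribution $\xi$,
\begin{equation}\label{sharp}
\xi(v^\sharp)=\sum_{k\ge0}\xi\bigl(\beta(\Delta)\phi_kv\bigr).
\end{equation}
Every $\ell\in\cB_0(Y)$ extends continuously to $\cH(Y)$, and $\ell(v^\sharp)=\ell(v)$.
\end{prop}

\begin{proof}
For $m\ge0$, Theorem \ref{fin} gives a finite expression $P^m\equiv\sum_lq_l(\Delta)b_lD_l$ modulo $\nchi\sD$, with polynomials $q_l$, with $b_l\in\mathcal F$ and with $D_l\in U(\fG)$. Put
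\[
v_{k,m}=\sum_l(\beta q_l)(\Delta)\,b_l\,D_l(P^{-m}\phi_kv).
\]
Then $v_{k,m}-\beta(\Delta)\phi_kv\in\nchi C_c^\infty(Y)$.

Let $\|f\|_j$ be the supremum of $P^j|Df|$ over $Y$ and over the monomials $D\in U(\fG)$ of order at most $j$. These seminorms increase with $j$ and define the topology of $\cS(Y)$. Each $\beta q_l$ is smooth with compact support. So the derivatives of order at most $j$ of $(\beta q_l)(\Delta)b_l$ are bounded by a constant times a power of $P$ whose exponent does not depend on $m$. Together with \eqref{growth} this gives
\[
\|v_{k,m}\|_j\le C_{m,j}\,2^{k(A_j-m)},
\]
where $A_j$ is independent of $k$ and $m$, and $C_{m,j}$ is independent of $k$.

Choose $m(j)\ge A_j+2$ and an increasing sequence $k(j)$ with $C_{m(j),j}\le2^{k(j)}$. Put $v_k'=v_{k,m(j)}$ for $k(j)\le k<k(j+1)$, and $v_k'=v_{k,0}$ for the finitely many smaller $k$. Then $\|v_k'\|_j\le2^{-k}$ for $k\ge k(j)$. So $v^\sharp=\sum v_k'$ converges in $\cS(Y)$, and it satisfies \eqref{sharp}.

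For $\ell\in\cB_0(Y)$ we have $\ell\beta(\Delta)=\ell$. Thus $\sum\ell(\phi_kv)$ converges for every $v\in\cH(Y)$. By the Banach--Steinhaus theorem, its sum is the required continuous extension.
\end{proof}

\section{The resolvent of the Casimir operator}\label{L2}

On the big cell $T(\R)\times N$, the measure of $Y$ is a constant multiple of $|2\rho(a)|\,da\,dn$. We normalize the constant to be $1$. Let $L^2(T)$ be the $L^2$-space of $T(\R)$ for $|2\rho(a)|\,da$. It is the same for both real forms. We write $z_T^\dagger$ for the formal adjoint of $z_T$.

Let $\Xi$ be the Harish-Chandra function of $\mathcal G$. We need two known estimates.

First, each $\mathcal G$-orbit in $Y$ is an open symmetric space whose tangent representation is the adjoint representation of the stabilizer. By the criterion of Benoist and Kobayashi \cite{BK}, $L^2(Y)$ is tempered. By \cite{CHH,Su}, there is then a continuous seminorm $\nu$ on $\cH(Y)$ with
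\begin{equation}\label{temp}
|\langle gv,w\rangle|\le\Xi(g)\,\nu(v)\,\nu(w)\qquad(g\in\mathcal G).
\end{equation}
Second, $N$ is a maximal unipotent subgroup of $\mathcal G$ and $\chi$ is nondegenerate. Hence, by \cite[Lemma B.3.1]{BP},
\begin{equation}\label{xi}
\int_N\Xi(n)\,(1+|\chi(n)|)^{-1}\,dn<\infty .
\end{equation}
The way we use these estimates follows the construction of Whittaker inner products in \cite[\S6.3]{SV} and \cite{LM}.

\begin{prop}\label{green}
The map $I_Y$ extends to a continuous map $\cH(Y)\to L^2(T)$, for which \eqref{radial} holds in the sense of distributions. For $z\in\fZ$, the operator $z_T^\dagger$ again comes from $\fZ$, and
\begin{equation}\label{greenid}
\langle z_TI_Y(v),I_Y(w)\rangle=\langle I_Y(v),z_T^\dagger I_Y(w)\rangle\qquad(v,w\in\cH(Y)).
\end{equation}
\end{prop}

\begin{proof}
Let $I^\zeta$ be the Kloosterman integral for $\zeta\chi$, where $\zeta>0$. For $h\in C_c^\infty(0,\infty)$, put $\hat h(s)=\int h(\zeta)e^{i\zeta s}d\zeta$. For $f,f'\in C_c^\infty(Y)$, integration over the big cell gives
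\begin{equation}\label{planch}
\int h(\zeta)\,\langle I^\zeta f,I^\zeta f'\rangle\,d\zeta=\int_N\hat h(\chi(n))\,\langle nf,f'\rangle\,dn .
\end{equation}
To justify this, take first $f=f'$ and $h\ge0$. The integrand on the left is nonnegative, so we may integrate first in $\zeta$. The resulting integral converges absolutely by \eqref{temp} and \eqref{xi}, applied to a test function which dominates $|f|$. The general case follows by polarization and linearity.

Let $b_\zeta=(\rho^\vee(\zeta),\rho^\vee(\zeta))\in\mathcal G$, and let $W\in\fG$ generate this one-parameter subgroup. Conjugation by $b_\zeta$ multiplies $\chi$ by $\zeta$. A change of variables gives
\[
\langle I^\zeta f,I^\zeta f'\rangle=\kappa(\zeta)\,\langle I_Y(b_\zeta f),I_Y(b_\zeta f')\rangle,
\]
where $\kappa(\zeta)$ is a real power of $\zeta$. So \eqref{planch}, \eqref{temp} and \eqref{xi} imply
\[
\int_1^2\|I_Y(b_\zeta f)\|^2d\zeta\le\mathrm{const}\cdot\nu(f)^2 .
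\]
For fixed $a$, apply the one-dimensional Sobolev inequality to $\zeta\mapsto I_Y(a,b_\zeta f)$, and then integrate in $a$. We obtain
\[
\|I_Y(f)\|^2\le\mathrm{const}\cdot\bigl(\nu(f)^2+\nu(Wf)^2\bigr).
\]
This gives the continuous extension. It agrees with the integral on $\cS(Y)$, and \eqref{radial} extends by continuity.

The formal adjoint $z^*$ of $z$ on $L^2(Y)$ lies in $\fZ$. The right side of \eqref{planch} is the same for $(zf,f')$ and for $(f,z^*f')$. The inner product on the left is now known to be continuous in $\zeta$. Hence
\[
\langle I_Y(zf),I_Y(f')\rangle=\langle I_Y(f),I_Y(z^*f')\rangle .
\]
Taking $f,f'$ supported in the big cell shows that $(z^*)_T=z_T^\dagger$. Now \eqref{greenid} follows by density.
\end{proof}

Since $\sum\phi_kv$ converges in $\cH(Y)$, applying \eqref{sharp} to $\xi=I_Y(a,\cdot)$ gives
\begin{equation}\label{Isharp}
I_Y(v^\sharp)=\beta(\Delta)\,I_Y(v).
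\end{equation}

The operator $C$ is a real multiple of the Casimir operator of $\mathcal G$. It is therefore essentially self-adjoint on $\cH(Y)$ \cite{NS}, and $C_T^\dagger=C_T$. For $c\notin\R$, the resolvent $R_c=(C-c)^{-1}$ is bounded on $L^2(Y)$ and commutes with $\mathcal G$. So it preserves $\cH(Y)$, and $C-c$ is a topological automorphism of $\cH(Y)$.

The next proposition is the heart of the paper. Put
\[
\mathcal U=I\bigl(\cH(G(\R))\bigr)+\gamma\,J\bigl(\cH(X)\bigr)\subset L^2(T).
\]
This space is stable under all the operators $z_T$.

\begin{prop}\label{hartogs}
Assume that $r\ge2$ and that every element of $\cS(G(\R)')$ has a transfer in $\cS(X)$. Then $C_T-c$ is injective on $\mathcal U$ for all $c\notin\R$.
\end{prop}

\begin{proof}
Write $Y=G(\R)$. For $u\in\mathcal U$ define $\xi_u(v)=\langle I(v),u\rangle$. This is a continuous linear form on $\cH(Y)$, whose restriction to $\cS(Y)$ is a Bessel distribution. Its order is bounded independently of $u$.

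For $f\in\cS(Y')$ and $z\in\fZ$ we have
\begin{equation}\label{mixed}
\langle z_TI(f),u\rangle=\langle I(f),z_T^\dagger u\rangle .
\end{equation}
Indeed, if $u$ comes from $G(\R)$, this is \eqref{greenid} on $G(\R)$. If $u$ comes from $X$, write $I(f)=\gamma J(\Phi)$ and use \eqref{greenid} on $X$.

Let $\mathcal K$ be the kernel of $C_T-c$ on $\mathcal U$. For $u\in\mathcal K$, formula \eqref{mixed} shows that
\[
\ell_u=\xi_u(C-\bar c)
\]
vanishes on $\cS(Y')$, and so belongs to $\cB_0(Y)$. These distributions have bounded order. By Proposition \ref{structure}(1), they lie in a finite-dimensional space. If $\ell_u=0$, then $\xi_u$ vanishes on $(C-\bar c)\cH(Y)=\cH(Y)$. This forces $u=0$, because $I(\cH(Y))$ contains $C_c^\infty(T(\R))$. So $\mathcal K$ has finite dimension.

Suppose that $\mathcal K\ne0$. It is stable under the commuting operators $z_T$, so it contains a joint eigenvector $u\neq0$. Since $r\ge2$, we may choose a second polynomial generator $z$ of $\fZ$ besides $C$. By \eqref{mixed} there is $c'\in\C$ such that $\ell'=\xi_u(z-c')$ belongs to $\cB_0(Y)$. We have
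\[
\ell_u(z-c')=\ell'(C-\bar c).
\]
The module $\cB_0(Y)$ is free, and $z-c'$ and $C-\bar c$ are coprime. Hence $\ell_u=\ell(C-\bar c)$ for some $\ell\in\cB_0(Y)$.

By Proposition \ref{trunc}, $\ell$ extends continuously to $\cH(Y)$. Then $\xi_u-\ell$ vanishes on $(C-\bar c)\cH(Y)=\cH(Y)$. Thus $\xi_u=\ell$ vanishes on the big cell, and $u=0$. This is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

We argue by induction on the absolute semisimple rank $r$, for all data $(G,\tau,\chi)$ at once. If $G$ is a torus, then $X=G(\R)$ and the statement is clear.

\begin{lem}\label{center}
If Theorem \ref{main} holds for $G_\der$ and all $\tau,\chi$, then it holds for $G$.
\end{lem}

\begin{proof}
Let $\det\colon G\to A=G/G_\der$ be the quotient map. It sends both $G(\R)$ and $X$ to $A(\R)$. The torus $T\cap G_\der$ is induced, so $T(\R)\to A(\R)$ is onto.

For $t\in T(\R)$, the map $y\mapsto yt$ identifies the transfer problem on the coset $G_\der t$ with the problem on $G_\der$ for the data
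\[
g\mapsto t\tau(g)t^{-1},\qquad u\mapsto\chi(t^{-1}ut).
\]
Write $Y_t=Y\cap G_\der t$. The pairs of transfers on this coset form a closed subspace $\Gamma$ of $\cS(G(\R)_t)\oplus\cS(X_t)$. By assumption $\Gamma$ projects onto each summand.

Let $Z$ be the identity component of the group of real points of the center of $G$. Surjections of Fr\'echet spaces remain surjective after taking the completed projective tensor product with $\cS(Z)$ \cite[Proposition 43.9]{Tr}. So transfer exists on $Z\times Y_t$, with $Z$ as a parameter. Multiplying by a power of $\gamma|_Z$, we may use the transfer factor $\gamma(za)$ at the point $(z,a)$.

The multiplication map $Z\times Y_t\to Y$ is a finite covering of the part of $Y$ lying over one connected component of $A(\R)$. Its covering group is $Z\cap G_\der$, for both real forms. Pull a given function back, transfer it, and average the transfer over this finite group. The result descends to a transfer on that part. As $A(\R)$ has finitely many components, the lemma follows.
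\end{proof}

From now on $G$ is semisimple and simply connected of rank $r\ge1$, and the theorem is assumed in smaller semisimple rank. The following descent is the one used for $\GL_n$ in \cite{J1,AG2}.

\begin{lem}\label{levi}
Every element of $\cS(G(\R)')$ has a transfer in $\cS(X')$, and conversely.
\end{lem}

\begin{proof}
The set $Y'$ is covered by the open sets $Y_j=\{\Delta_j\ne0\}=\{\Delta_j\Delta_{\bar\jmath}\neq0\}$. It is enough to treat $\cS(Y_j)$.

Let $MU_P$ be the standard parabolic subgroup which omits the simple roots $j$ and $\bar\jmath$. Then $M$ is stable under $\tau$, and its derived group is simply connected. Let $Y_M=Y\cap M$, and let $N_P$ be the real form of $U_P\times U_P$ inside $N$. The action gives a Nash isomorphism $Y_M\times N_P\to Y_j$. Hence
\[
f\longmapsto f_M,\qquad f_M(m)=\int_{N_P}f(m\cdot n)e^{i\chi(n)}dn,
\]
maps $\cS(Y_j)$ onto $\cS(Y_M)$, and $I_Y(f)=I_{Y_M}(f_M)$. Since $\gamma$ is also a transfer factor for $M$, the induction hypothesis applies.
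\end{proof}

For either real form let $\mathcal T(Y)\subset\cS(Y)$ be the space of functions that have a transfer. It contains $\nchi\cS(Y)$, and it is stable under multiplication by $\beta(\Delta)$ for $\beta\in C_c^\infty(\mathfrak B)$. By Lemma \ref{levi} it contains $\cS(Y')$. In view of Proposition \ref{borel}, it remains to prove the following.

\begin{prop}\label{detect}
If $\ell\in\cB_0(Y)$ vanishes on $\mathcal T(Y)$, then $\ell=0$.
\end{prop}

\begin{proof}
\emph{The case $r\ge2$.} Let $c\notin\R$, and let $f\in\cS(G(\R)')$ and $\Phi\in\cS(X')$ be transfers of each other. The element $I(R_cf)-\gamma J(R_c\Phi)$ of $\mathcal U$ is killed by $C_T-c$. By Proposition \ref{hartogs} it is zero. By \eqref{Isharp}, the Schwartz functions $(R_cf)^\sharp$ and $(R_c\Phi)^\sharp$ are therefore transfers of each other.

By Lemma \ref{levi}, it follows for both real forms that $(R_cv)^\sharp\in\mathcal T(Y)$ for all $v\in\cS(Y')$. By Proposition \ref{trunc},
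\[
\ell(R_cv)=\ell\bigl((R_cv)^\sharp\bigr)=0 .
\]
As $R_c$ commutes with $\nchi$, this says that $\ell R_c\in\cB_0(Y)$. Hence $\ell=(\ell R_c)(C-c)$ is divisible by $C-c$ in $\cB_0(Y)$, for every $c\notin\R$. A nonzero element of a free $\fZ$-module is divisible by only finitely many of the primes $C-c$. So $\ell=0$.

\emph{The case $r=1$.} This also follows from \cite{AG2}. We give the computation, since it is the source of the transfer factor.

In a suitable pinning of $\mathrm{SL}_2$ we have $\chi(u)=u_{12}$ and $\tau(g)=t\,{}^{\mathrm t}g\,t^{-1}$, with $t\in\GL_2(\R)$ diagonal. Multiply on the left by $t^{-1}$ and rescale. The two real forms become the real matrices and the Hermitian matrices of a fixed determinant $\pm1$, with the usual transposition.

A matrix with $y_{11}=0$ is relevant exactly when $y_{12}=y_{21}$. For determinant $+1$ neither real form contains such a matrix, so $\cB_0(Y)=0$. For determinant $-1$, both contain the two relevant points $y_\epsilon=\left(\begin{smallmatrix}0&\epsilon\\ \epsilon&0\end{smallmatrix}\right)$, $\epsilon=\pm1$. By Proposition \ref{structure}(2), it is enough to show that every test function $f$ supported near $y_\epsilon$ has a transfer.

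Write the points of the two real forms as
\[
\begin{pmatrix}a&s+x\\ s-x&d\end{pmatrix},\qquad \begin{pmatrix}a&s+ix\\ s-ix&d\end{pmatrix}.
\]
Then $s^2=1+ad\pm x^2$, with the upper sign for the real matrices. The phase in the Kloosterman integral is $2s/a$, and the measure is a constant times $a^{-2}ds\,dx$. Near $y_\epsilon$ use the coordinates $a$, $d'=d/(1+|s|)$ and $x'=x/\sqrt{1+|s|}$. The phase becomes $2\epsilon(1/a+d'\pm x'^2/a)$. Integration in $d'$ gives
\[
I_Y(a,f)=|a|^{-1}e^{2i\epsilon/a}\int F(a,x')\,e^{\pm2i\epsilon x'^2/a}\,dx',
\]
where $F$ can be any test function supported near the origin. By the Fourier transform of a Gaussian, this equals
\[
|a|^{-1/2}\,e^{2i\epsilon/a}\,e^{\pm i\pi\epsilon\sgn(a)/4}\,\varphi(a),\qquad\varphi\in C_c^\infty(\R).
\]
Taking $F(a,x')$ independent of $x'$ near $x'=0$ shows that every Taylor series at $0$ occurs for $\varphi$.

The ratio of the two eighth roots of unity is $i\epsilon\sgn(a)$, a constant times $\gamma(a)$. So $f$ has a transfer up to an error which is compactly supported in $\R$ and flat at $a=0$. This error lies in $\cS(\R^\times)$. It is therefore the Kloosterman integral of a Schwartz function on the big cell, and can be absorbed.
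\end{proof}

Propositions \ref{borel} and \ref{detect} give the theorem for $G$. Lemma \ref{center} then completes the induction, and Theorem \ref{main} is proved. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
The pairs of transfers form a closed subspace of $\cS(G(\R))\oplus\cS(X)$. It maps onto both quotients, with the same kernel $\ker I\oplus\ker J$. The open mapping theorem gives the isomorphism. It commutes with $\fZ$ by \eqref{radial}, since $\gamma$ is locally constant.
\end{proof}

\section{Arbitrary quasi-split groups}\label{last}

Let now $G$ be any connected quasi-split reductive group over $\R$. Choose a $z$-extension
\[
1\to S\to\tilde G\to G\to1 ,
\]
so that $S$ is a central induced torus and $\tilde G_\der$ is simply connected. The data $\tau$ and $\chi$ lift to $\tilde G$. Let $\tilde T$, $\tilde X$ and $\gamma$ be the resulting torus, twisted form and transfer factor. Since $H^1(\R,S)=1$, the maps $\tilde G(\R)\to G(\R)$ and $\tilde X\to X$ are principal $S(\R)$-bundles.

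Let $\cS(X,\gamma)$ be the space of functions on $\tilde X$ of the form
\begin{equation}\label{section}
\Phi(x)=\int_{S(\R)}\tilde\Phi(sx)\gamma(s)\,ds,\qquad\tilde\Phi\in\cS(\tilde X).
\end{equation}
These are the Schwartz sections of the line bundle on $X$ defined by the restriction of $\gamma$ to $S(\R)$. For such $\Phi$, the function $\gamma J(\Phi)$ on $\tilde T(\R)$ descends to $T(\R)$.

\begin{thm}\label{general}
As spaces of functions on $T(\R)$,
\[
\{I(f)\mid f\in\cS(G(\R))\}=\{\gamma J(\Phi)\mid\Phi\in\cS(X,\gamma)\}.
\]
\end{thm}

\begin{proof}
Integration over $S(\R)$ maps $\cS(\tilde G(\R))$ onto $\cS(G(\R))$. Suppose that $\tilde f$ and $\tilde\Phi$ are transfers of each other. Let $f$ be the image of $\tilde f$, and define $\Phi$ by \eqref{section}. For $a\in\tilde T(\R)$, the orbit of $a$ under $S(\R)\times N$ is closed, so Fubini's theorem applies and gives
\[
I(a,f)=\int_{S(\R)}I(sa,\tilde f)\,ds=\int_{S(\R)}\gamma(sa)J(sa,\tilde\Phi)\,ds=\gamma(a)J(a,\Phi).
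\]
By Theorem \ref{main} for $\tilde G$, either $\tilde f$ or $\tilde\Phi$ can be prescribed.
\end{proof}

\begin{thebibliography}{CHH}

\bibitem[AG1]{AG1} A. Aizenbud and D. Gourevitch, \emph{Schwartz functions on Nash manifolds}, Int. Math. Res. Not. (2008), Art. ID rnm155.

\bibitem[AG2]{AG2} A. Aizenbud and D. Gourevitch, \emph{Smooth transfer of Kloosterman integrals (the Archimedean case)}, Amer. J. Math. 135 (2013).

\bibitem[AM]{AM} U. K. Anandavardhanan and N. Matringe, \emph{Test vectors for finite periods and base change}, Adv. Math. 360 (2020).

\bibitem[BK]{BK} Y. Benoist and T. Kobayashi, \emph{Tempered reductive homogeneous spaces}, J. Eur. Math. Soc. 17 (2015).

\bibitem[Be]{Be} J. Bernstein, \emph{On the support of Plancherel measure}, J. Geom. Phys. 5 (1988).

\bibitem[BP]{BP} R. Beuzart-Plessis, \emph{A local trace formula for the Gan--Gross--Prasad conjecture for unitary groups: the Archimedean case}, Ast\'erisque 418 (2020).

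\bibitem[BF]{BF} R. Bezrukavnikov and M. Finkelberg, \emph{Equivariant Satake category and Kostant--Whittaker reduction}, Mosc. Math. J. 8 (2008).

\bibitem[CCL]{CCL} L. Cai, J. Chai and Y. Liu, \emph{Bessel distributions and Kloosterman sums}, arXiv:2606.29852.

\bibitem[CHH]{CHH} M. Cowling, U. Haagerup and R. Howe, \emph{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. 387 (1988).

\bibitem[FLO]{FLO} B. Feigon, E. Lapid and O. Offen, \emph{On representations distinguished by unitary groups}, Publ. Math. IH\'ES 115 (2012).

\bibitem[GG]{GG} W. L. Gan and V. Ginzburg, \emph{Quantization of Slodowy slices}, Int. Math. Res. Not. (2002).

\bibitem[J1]{J1} H. Jacquet, \emph{Smooth transfer of Kloosterman integrals}, Duke Math. J. 120 (2003).

\bibitem[J2]{J2} H. Jacquet, \emph{Kloosterman identities over a quadratic extension}, Ann. of Math. 160 (2004); \emph{II}, Ann. Sci. \'Ec. Norm. Sup. 38 (2005).

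\bibitem[JY]{JY} H. Jacquet and Y. Ye, \emph{Une remarque sur le changement de base quadratique}, C. R. Acad. Sci. Paris 311 (1990).

\bibitem[Ko]{Ko} B. Kostant, \emph{On Whittaker vectors and representation theory}, Invent. Math. 48 (1978).

\bibitem[LM]{LM} E. Lapid and Z. Mao, \emph{A conjecture on Whittaker--Fourier coefficients of cusp forms}, J. Number Theory 146 (2015).

\bibitem[Li]{Li} W. Lichtenstein, \emph{A system of quadrics describing the orbit of the highest weight vector}, Proc. Amer. Math. Soc. 84 (1982).

\bibitem[MW]{MW} Z. Mao and C. Wan, \emph{The unit and spherical Hecke fundamental lemmas for the Friedberg--Jacquet comparison}, arXiv:2611.39863.

\bibitem[NS]{NS} E. Nelson and W. F. Stinespring, \emph{Representation of elliptic operators in an enveloping algebra}, Amer. J. Math. 81 (1959).

\bibitem[Ng]{Ng} B. C. Ng\^o, \emph{Faisceaux pervers, homomorphisme de changement de base et lemme fondamental de Jacquet et Ye}, Ann. Sci. \'Ec. Norm. Sup. 32 (1999).

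\bibitem[Pr]{Pr} D. Prasad, \emph{A `relative' local Langlands correspondence}, arXiv:1512.04347.

\bibitem[SV]{SV} Y. Sakellaridis and A. Venkatesh, \emph{Periods and harmonic analysis on spherical varieties}, Ast\'erisque 396 (2017).

\bibitem[St]{St} R. Steinberg, \emph{Lectures on Chevalley groups}, Yale University, 1967.

\bibitem[Su]{Su} B. Sun, \emph{Bounding matrix coefficients for smooth vectors}, Proc. Amer. Math. Soc. 137 (2009).

\bibitem[Tr]{Tr} F. Tr\`eves, \emph{Topological vector spaces, distributions and kernels}, Academic Press, 1967.

\bibitem[Y]{Y} C. Yang, \emph{Distinguished representations, Shintani base change and a finite field analogue of a conjecture of Prasad}, arXiv preprint, May 2019.

\end{thebibliography}

\end{document}
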